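\documentclass[10pt]{amsart}
\usepackage{amssymb}
\title{Homotopy Finiteness and the Squaring Operation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{DG categories, derived categories, rigid dualizing
complexes, homotopy finiteness.}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{conv}[equation]{Convention}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\opn}{\operatorname}
\newcommand{\msf}{\mathsf}
\newcommand{\mcal}{\mathcal}
\newcommand{\mrm}{\mathrm}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
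\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}_{\mathrm{c}}}
\newcommand{\Ae}{\mathcal{A}^{\mathrm{e}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Lot}{\otimes^{\mathrm{L}}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sRHom}{\mathrm{R}\mathcal{H}om}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\iso}{\xrightarrow{\simeq}}

\begin{document}

\begin{abstract}
Let $\K$ be a perfect field and $X$ a separated $\K$-scheme of finite
type. We prove that the bounded derived category of coherent sheaves
on $X$ is a homotopically finite DG category. Kontsevich conjectured
this finiteness, and Efimov proved it in characteristic $0$ using
resolution of singularities. Our proof works in every characteristic.
It also allows $\cO_X$ to be replaced by any coherent non-positive
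sheaf of DG algebras, commutative or not.

One step of the proof is phrased in terms of rigid complexes. Rigidity
identifies the morphisms in the derived category with a two variable
squaring operation, which is represented by the diagonal bimodule.
We break this bimodule into pieces whose functors factor through
simpler categories, and show that this forces homotopy finiteness.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Homotopically finite DG categories were introduced by To\"en and
Vaqui\'e \cite{TV}, who called them DG categories of finite type.
Up to Morita equivalence and retracts, they are the DG categories
given by finitely many generators, relations and higher relations.
They are smooth, and they have locally algebraic moduli stacks of
objects. Smoothness is a weaker condition: the field $\K(t)$ is smooth
over $\K$, but it is not homotopically finite.

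Let $X$ be a separated scheme of finite type over a field $\K$, and let
$\Db(\cO_X)$ be the DG category of complexes with bounded coherent
cohomology. Lunts \cite{Lu} showed that $\Db(\cO_X)$ is smooth when
$\K$ is perfect, however singular $X$ may be. Kontsevich conjectured
that it is homotopically finite, and Efimov \cite{Ef1} proved this when
$\K$ has characteristic $0$. His proof depends on Hironaka's theorem,
through the categorical resolutions of Kuznetsov and Lunts \cite{KL}.
As far as we know the problem has remained open in positive
characteristic. We settle it here.

From now on in the introduction $\K$ is perfect, and schemes are
separated and of finite type over $\K$. A {\em coherent DG algebra} on
$X$ is a sheaf $\cA = \bigoplus_{i \leq 0} \cA^i$ of associative DG
$\cO_X$-algebras that is coherent as an $\cO_X$-module. We write
$\Db(\cA)$ for the derived category of DG $\cA$-modules with bounded
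coherent cohomology.

\begin{thm} \label{thm0.1}
Let $\K$ be a perfect field, let $X$ be a separated $\K$-scheme of
finite type, and let $\cA$ be a coherent DG algebra on $X$. Then the DG
category $\Db(\cA)$ is homotopically finite over $\K$.
\end{thm}

This is Theorem \ref{thm6.1} below. Besides $\Db(\cO_X)$, it covers
singularity categories, algebras that are finite over a finitely
generated center, equivariant sheaves for finite groups of any order,
and derived zero loci; see Corollary \ref{cor6.1}. The statement is
false over every imperfect field (Remark \ref{rem6.1}).

The obvious induction on dimension does not work. If $Z \subset X$ is
closed with smooth complement $U$, then $\Db(\cO_X)$ is an extension of
$\Db(\cO_U)$ by the category of complexes supported on $Z$, and this
last category is usually not even smooth. So we decompose the identity
functor rather than the category. The next result says that this is
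enough.

\begin{thm} \label{thm0.2}
Let $\msf{C}$ be a smooth DG category. Assume that the identity functor
of $\msf{C}$ can be obtained, using shifts, cones and direct summands,
from endofunctors that factor through homotopically finite DG
categories. Then $\msf{C}$ is homotopically finite.
\end{thm}

See Theorem \ref{thm1.1}. To verify smoothness we use
the squaring operation. For a homomorphism $A \to B$ of commutative
rings, Yekutieli and Zhang \cite{YZ} defined
\[ \Sq_{B/A} M :=
\RHom_{\tilde{B} \otimes_A \tilde{B}}(B, M \Lot_A M) , \]
where $\tilde{B} \to B$ is a flat DG algebra resolution. Following Van
den Bergh \cite{VdB}, they called a complex rigid when it is equipped
with an isomorphism to its square. We need a version in two variables.
Let $\Delta : X \to X \times X$ be the diagonal and let
$\Ae := \cA \boxtimes \cA^{\op}$. For a left DG module $M$ and a right
DG module $N$ put
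\[ \Sq_{\cA}(M, N) := \RHom_{\Ae}(\Delta_* \cA, M \boxtimes N) . \]

\begin{thm} \label{thm0.3}
Let $\mrm{D}$ be the duality defined by the rigid dualizing complex of
$X$. There is an isomorphism
$\Sq_{\cA}(N, \mrm{D} M) \cong \RHom_{\cA}(M, N)$
of bimodules over $\Db(\cA)$. Consequently $\Db(\cA)$ is smooth.
\end{thm}

This combines Theorem \ref{thm3.1} and Corollary \ref{cor3.1}. It
remains to decompose the bimodule $\Delta_* \cA$. The model case is a
domain $B$ with a separable Noether normalization $A \to B$, which is
usually not flat. There a single class in $\mrm{H}^0 \Sq_{B/A} B$
builds the identity functor out of two functors, one factoring through
$A$ and the other through a hypersurface in $\opn{Spec} B$ (Example
\ref{exa5.1}). A proper scheme need not admit a finite projection to a
smooth one, so in general we work over $\K$ and prove the following.

\begin{thm} \label{thm0.4}
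Assume that $X$ is proper and $\cA = \cA^0$. Let $U \subset X$ be an
affine open set such that the ring $\cA(U)$ has finite global
dimension, and let $\cI \subset \cO_X$ be the ideal of its complement.
Then for some $n$ the identity functor of $\Db(\cA)$ can be obtained,
using shifts, cones and direct summands, from functors that factor
through $\Perf \K$ or through $\Db(\cA / \cI^n \cA)$.
\end{thm}

It reappears as Theorem \ref{thm5.1}. Nilpotent ideals are handled
separately, in Section \ref{sec4}. That step leaves the commutative
world even when $\cA = \cO_X$.

Several ingredients have earlier sources. For $\cA = \cO_X$ the
smoothness in Theorem \ref{thm0.3} is the theorem of Lunts, and our
proof adapts his, including the generation argument that goes back to
Rouquier \cite{Ro}. For algebras finite over their centers smoothness
is due to Elagin, Lunts and Schn\"urer \cite{ELS}. Two variable forms
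of rigidity over commutative rings and schemes are in \cite{AILN}. The
Auslander algebra of Section \ref{sec4} is used for the same purpose
in \cite{KL, Ef1}, and a DG version is in \cite{Or}. Building the
diagonal from perfect kernels and Koszul objects is an idea found in
work on strong generation, such as \cite{Ne} and \cite{IT}. Theorem
\ref{thm0.2} is in the spirit of finite domination in topology; compare
\cite{Ef3}. What is new here is the use of a decomposition of the
identity functor, up to direct summands, as a substitute for resolution
of singularities.

\tableofcontents

\section{DG Categories} \label{sec1}

We begin by fixing the categorical language and proving the finiteness
criterion. Here the field $\K$ is arbitrary. Unadorned tensor products
are over $\K$.

Let $\msf{Cat}$ be the $\infty$-category obtained from small
$\K$-linear DG categories by inverting Morita equivalences. We always
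represent an object of $\msf{Cat}$ by a pretriangulated DG category
whose homotopy category is idempotent complete. A {\em functor} is a
morphism in $\msf{Cat}$, that is, a quasi-functor. A full subcategory
is {\em thick} if it is closed under shifts, cones and direct summands,
and $\thick(\Sigma)$ is the thick subcategory generated by a collection
of objects $\Sigma$.

The following facts are standard; see \cite{To, TV, Ke, Dr}.
\begin{enumerate}
\item[(C1)] $\msf{Cat}$ is closed symmetric monoidal. We write
$\Fun(\msf{C}, \msf{D})$ for its internal Hom. The tensor product
$\msf{C}^{\op} \otimes \msf{D}$ is the category of perfect bimodules,
namely the thick subcategory generated by the representable bimodules
\[ (d, c) \mapsto \msf{C}(c_0, c) \otimes \msf{D}(d, d_0) . \]
Sending $F$ to the bimodule $(d, c) \mapsto \msf{D}(d, Fc)$ embeds
$\Fun(\msf{C}, \msf{D})$ as a full subcategory of the derived category
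of all bimodules. Under this embedding, composition with a functor
$\msf{D} \to \msf{D}'$ becomes extension of scalars.
\item[(C2)] In a filtered colimit in $\msf{Cat}$ every object comes
from some stage, and the Hom complexes are the colimits of the Hom
complexes at the stages. The tensor product commutes with colimits.
\item[(C3)] A thick subcategory $\msf{S} \subset \msf{C}$ has a
quotient $\msf{C} / \msf{S}$ in $\msf{Cat}$. Its homotopy category is
the idempotent completion of the Verdier quotient, and
$\Fun(\msf{C} / \msf{S}, \msf{D})$ is the full subcategory of
$\Fun(\msf{C}, \msf{D})$ on the functors that kill $\msf{S}$.
\end{enumerate}

We shall also use the following observation. If the image of $M$ in
$\msf{C} / \msf{S}$ lies in the thick subcategory generated by the
images of the objects of $\Sigma$, then
\begin{equation} \label{eqn1.1}
M \in \thick(\msf{S} \cup \Sigma) .
\end{equation}
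Indeed, $M$ then vanishes in the quotient by
$\thick(\msf{S} \cup \Sigma)$.

\begin{dfn}
Let $\msf{C} \in \msf{Cat}$.
\begin{enumerate}
\item $\msf{C}$ is {\em smooth} if the bimodule of its identity functor
$\id_{\msf{C}}$ is perfect.
\item $\msf{C}$ is {\em homotopically finite} if the mapping space
functor $\opn{Map}(\msf{C}, -)$ on $\msf{Cat}$ commutes with filtered
colimits.
\end{enumerate}
\end{dfn}

By \cite[Section 2]{TV}, condition (2) holds if and only if $\msf{C}$
is Morita equivalent to a homotopy retract of a DG algebra that is
built from $\K$ by freely adjoining finitely many generators, one after
another. In that case $\msf{C}$ is smooth, and $\msf{C} = \thick(G)$
for a single object $G$. The zero category and $\Perf \K$ are
homotopically finite.

The next lemma is well known; cf.\ \cite{Ef1}.

\begin{lem} \label{lem1.1}
If $\msf{C}$ is homotopically finite and $E \in \msf{C}$, then
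$\msf{C} / \thick(E)$ is homotopically finite.
\end{lem}

\begin{proof}
By (C3), $\opn{Map}(\msf{C} / \thick(E), \msf{D})$ is the union of the
components of $\opn{Map}(\msf{C}, \msf{D})$ on which $F(E) \cong 0$.
By (C2), an object that becomes zero in a filtered colimit becomes zero
at some stage.
\end{proof}

\begin{dfn}
A functor $T : \msf{C} \to \msf{C}$ is {\em finitely dominated} if it
is isomorphic to a composition $\msf{C} \to \msf{B} \to \msf{C}$ with
$\msf{B}$ homotopically finite.
\end{dfn}

\begin{thm} \label{thm1.1}
Let $\msf{C} \in \msf{Cat}$ be smooth. Assume that $\id_{\msf{C}}$ lies
in the thick subcategory of $\Fun(\msf{C}, \msf{C})$ generated by the
finitely dominated functors. Then $\msf{C}$ is homotopically finite.
\end{thm}

\begin{proof}
Let $\{ \msf{D}_i \}$ be a filtered system with colimit $\msf{D}$. We
shall show that
\[ \gamma : \varinjlim \Fun(\msf{C}, \msf{D}_i) \to
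\Fun(\msf{C}, \msf{D}) \]
is an equivalence. The theorem follows by passing to the underlying
spaces of objects.

\medskip \noindent Step 1.
The bimodule of a functor $F : \msf{C} \to \msf{D}'$ is obtained from
that of $\id_{\msf{C}}$ by extension of scalars along $F$. Since
$\msf{C}$ is smooth, this bimodule is perfect. Thus
$\Fun(\msf{C}, \msf{D}')$ is a full subcategory of
$\msf{C}^{\op} \otimes \msf{D}'$, naturally in $\msf{D}'$. By (C2) it
follows that $\gamma$ is fully faithful. The source of $\gamma$ is
pretriangulated and idempotent complete, so the essential image
$\msf{L}$ of $\gamma$ is thick.

\medskip \noindent Step 2.
Fix $F : \msf{C} \to \msf{D}$. The endofunctors $T$ of $\msf{C}$ such
that $F \circ T \in \msf{L}$ form a thick subcategory. Suppose that $T$
is a composition
$\msf{C} \xrightarrow{\Phi} \msf{B} \xrightarrow{\Psi} \msf{C}$
with $\msf{B}$ homotopically finite. Then $F \circ \Psi$ lifts to a
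functor $H : \msf{B} \to \msf{D}_i$ for some $i$, and $H \circ \Phi$ is
a lift of $F \circ T$. So this thick subcategory contains all finitely
dominated functors, and hence it contains $\id_{\msf{C}}$. Therefore
$F \in \msf{L}$.
\end{proof}

\section{Coherent DG Algebras} \label{sec2}

The purpose of this section is to establish localization and generation
properties of the categories $\Db(\cA)$.

\begin{conv}
In the rest of the paper $\K$ is perfect. Schemes are separated and of
finite type over $\K$, and products are over $\K$. The projections from
a product are $\mrm{p}_1$ and $\mrm{p}_2$.
\end{conv}

A {\em coherent DG algebra} on $X$ is a sheaf
$\cA = \bigoplus_{i \leq 0} \cA^i$ of associative unital DG
$\cO_X$-algebras, with $\cO_X$ acting centrally, that is coherent as an
$\cO_X$-module. In particular $\cA$ is bounded. If $\cA = \cA^0$ we
call it a {\em coherent algebra}. Ideals are two-sided, coherent, and
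closed under the differential.

Let $\msf{D}(\cA)$ be the DG enhanced derived category of sheaves of
left DG $\cA$-modules. The full subcategory $\Db(\cA)$ consists of the
objects $M$ such that $\bigoplus_i \mrm{H}^i M$ is a coherent
$\cO_X$-module. It is an object of $\msf{Cat}$, and a
quasi-isomorphism of coherent DG algebras induces an equivalence.
Derived functors are computed with K-flat and K-injective resolutions.
We regard them as quasi-functors, and the canonical morphisms between
them as morphisms of quasi-functors. Such a morphism is invertible as
soon as it is invertible on each object.

Since $\cA$ is non-positive, the truncations $\tau^{\leq j}$ and
$\tau^{\geq j}$ are defined on $\msf{D}(\cA)$. So $\Db(\cA)$ is
generated by the coherent $\mrm{H}^0 \cA$-modules. Repeatedly killing
the top cohomology gives the usual {\em local approximation}: given
$M \in \Db(\cA)$ and an integer $m$, near any point of $X$ there is a
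morphism $P \to M$, with $P$ a finite extension of shifts of $\cA$,
whose cone has no cohomology in degrees $\geq -m$.

\begin{lem} \label{lem2.1}
Let $\cA$ be a coherent algebra on $X$. Let $\cI \subset \cO_X$ be a
coherent ideal with zero set $Z$, and let $U := X - Z$. Let
$\msf{S} \subset \Db(\cA)$ consist of the objects whose cohomology is
supported on $Z$.
\begin{enumerate}
\item $\Db(\cA)$ is the bounded derived category of the abelian
category $\msf{Coh}\, \cA$ of coherent $\cA$-modules.
\item Restriction induces an equivalence
$\Db(\cA) / \msf{S} \iso \Db(\cA|_U)$, and $\msf{S}$ is generated by
the coherent $\cA / \cI \cA$-modules.
\item Every object of $\msf{S}$ is isomorphic to a bounded complex of
coherent $\cA / \cI^n \cA$-modules, for some $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Every quasi-coherent $\cO_X$-module embeds in a quasi-coherent
module $I$ that is injective among all $\cO_X$-modules
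\cite[Section II.7]{RD}. For such $I$ the $\cA$-module
$\mcal{H}om_{\cO_X}(\cA, I)$ is quasi-coherent and injective, and every
quasi-coherent $\cA$-module embeds in one of these. Also, every
quasi-coherent $\cA$-module is the union of its coherent submodules.
So the usual commutative argument applies.

\medskip \noindent
(2) On quasi-coherent modules, restriction to $U$ is exact and has a
fully faithful right adjoint. Passing to noetherian objects, we see
that $\msf{Coh}\, \cA|_U$ is the Serre quotient of $\msf{Coh}\, \cA$ by
the modules supported on $Z$. By \cite[Theorem 3.2]{Mi}, the bounded
derived category of a Serre quotient is the Verdier quotient by the
complexes with cohomology in the Serre subcategory. This gives the
equivalence. For the second assertion, truncate and filter by the
powers of $\cI$.

\medskip \noindent
(3) Represent the object by a bounded complex $M$ of coherent modules.
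Suppose that its terms of degree less than $j$ are supported on $Z$.
Then so is the kernel of $\mrm{d} : M^j \to M^{j+1}$. By the
Artin--Rees lemma this kernel meets $\cI^l M^j$ in zero for $l \gg 0$.
So the subcomplex $\cI^l M^j \to \mrm{d}(\cI^l M^j)$ is acyclic. After
dividing by it, the terms of degree at most $j$ are supported on $Z$.
Repeat.
\end{proof}

\begin{lem} \label{lem2.2}
Let $\cA$ be a coherent DG algebra, and let $e$ be an idempotent global
section of $\cA^0$. Then the functor
\[ q : \Db(\cA) \to \Db(e \cA e), \quad M \mapsto e M \]
is the quotient by its kernel. The kernel is generated by the image of
$\Db(\cA / \cA e \cA)$.
\end{lem}

\begin{proof}
On the full derived categories, $q$ commutes with truncations. It has
the left adjoint $L := \cA e \Lot_{e \cA e} -$, and the unit
$\id \to q L$ is invertible. For $M \in \Db(e \cA e)$, local
approximation shows that the cohomology sheaves of $L M$ are coherent
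and vanish in high degrees. So
$L_m M := \tau^{\geq -m} L M$ is in $\Db(\cA)$, and $q L_m M \cong M$
for $m \gg 0$. Thus $q$ is essentially surjective.

Let $P, Q \in \Db(\cA)$ and $m \gg 0$. The counit factors through a
morphism $s : L_m q P \to P$. As $q(s)$ is invertible, $s$ becomes
invertible in the quotient by the kernel of $q$. Moreover
\[ \opn{Hom}(L_m q P, Q) \cong \opn{Hom}(L q P, Q) \cong
\opn{Hom}(q P, q Q) . \]
So every morphism $qP \to qQ$ comes from a fraction with denominator
$s$. And if $h : P \to Q$ satisfies $q(h) = 0$, then $h \circ s = 0$.
Hence $q$ is full and faithful on the quotient.

Finally, an object lies in the kernel exactly when its cohomology
sheaves are modules over $\mrm{H}^0(\cA / \cA e \cA)$.
\end{proof}

\begin{lem} \label{lem2.3}
Let $\cA$ be a nonzero coherent algebra on $X$. At least one of the
following holds.
\begin{enumerate}
\item[(i)] $\cA$ has a nonzero ideal whose square is zero.
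\item[(ii)] There is an affine open set $U \subset X$ such that
$\cA(U)$ is a nonzero Azumaya algebra over a smooth $\K$-algebra.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta$ be a generic point of the support of $\cA$. The ring
$\cA_{\eta}$ is artinian.

Suppose it is not semisimple. Then it has a nonzero ideal
$\mathfrak{n}$ with $\mathfrak{n}^2 = 0$. Let $\mcal{J}$ be the largest
ideal of $\cA$ with $\mcal{J}_{\eta} = \mathfrak{n}$, and let
$\cI \subset \cO_X$ be the annihilator of $\mcal{J}^2$. Then
$\cI_{\eta} = \cO_{X, \eta}$. So the ideal $\cI \mcal{J}$ is nonzero,
and its square is zero.

Now suppose $\cA_{\eta}$ is semisimple. It is then Azumaya over its
center, which is a finite product of fields. Take an affine
neighborhood $U$ of $\eta$, and let $C$ be the center of $\cA(U)$. This
is a finite $\cO_X(U)$-algebra, and its formation commutes with
localization. The primes of $C$ at which $C$ is smooth over $\K$ and
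$\cA(U)$ is Azumaya over $C$ form an open set. Because $\K$ is perfect,
this set contains all primes lying over $\eta$. The image of its
complement in $U$ is closed and misses $\eta$, so (ii) holds after
shrinking $U$.
\end{proof}

An Azumaya algebra $B$ over a smooth $\K$-algebra $C$ has finite global
dimension, because $B$ is projective over $C$ and every $B$-module $M$
is a direct summand of $B \otimes_C M$. The class of such algebras is
closed under tensor products over $\K$.

Given coherent DG algebras $\cA$ on $X$ and $\cB$ on $Y$, the external
product $\cA \boxtimes \cB$ is a coherent DG algebra on $X \times Y$.
Since $\K$ is a field, the external product of DG modules is exact in
each variable.

\begin{prop} \label{prop2.1}
The category $\Db(\cA \boxtimes \cB)$ is generated, as a thick
subcategory, by the objects $M \boxtimes N$ with $M \in \Db(\cA)$ and
$N \in \Db(\cB)$.
\end{prop}

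\begin{proof}
By truncation we may replace $\cA$ and $\cB$ with $\mrm{H}^0 \cA$ and
$\mrm{H}^0 \cB$. We may assume that both are nonzero. Let $\msf{T}$ be
the thick subcategory in question. By noetherian induction we may also
assume that $\msf{T}$ contains every coherent module that is killed by
a nonzero ideal of $\cA$ or by a nonzero ideal of $\cB$.

Suppose one of the two algebras has a nonzero ideal $\cN$ with
$\cN^2 = 0$. For a coherent module $W$, both $\cN W$ and $W / \cN W$
are killed by $\cN$. So $W \in \msf{T}$, and we are done.

Otherwise choose $U \subset X$ and $V \subset Y$ as in Lemma
\ref{lem2.3}(ii). Let $\cI_1$ and $\cI_2$ be the ideals of their
complements. The ideals $\cI_1 \cA$ and $\cI_2 \cB$ are nonzero. If $W$
is killed by $\cI_1 \boxtimes \cI_2$, then $\cI_2 W$ is killed by
$\cI_1$ and $W / \cI_2 W$ is killed by $\cI_2$; so $W \in \msf{T}$. By
Lemma \ref{lem2.1}(2), $\msf{T}$ contains the kernel of restriction to
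$U \times V$. The ring $\cA(U) \otimes \cB(V)$ has finite global
dimension, so the quotient category is generated by the image of
$\cA \boxtimes \cB \in \msf{T}$. Now apply (\ref{eqn1.1}).
\end{proof}

\section{Rigidity and Smoothness} \label{sec3}

Our aim here is to express the morphisms in $\Db(\cA)$ through the
squaring operation, and to deduce smoothness.

Let $\pi : X \to \opn{Spec} \K$ be the structural morphism, and let
$R := \pi^! \K$. This is a dualizing complex on $X$. Flat base change
and the tensor product formula for the twisted inverse image
\cite[Sections 4.8--4.9]{Li} give
$R \boxtimes R \cong (\pi \times \pi)^! \K$. Applying $\Delta^!$, we
obtain an isomorphism
\begin{equation} \label{eqn3.1}
\rho : R \iso \Delta^! (R \boxtimes R) .
\end{equation}
When $X = \opn{Spec} B$ this is an isomorphism
$R \cong \Sq_{B / \K} R$; thus $R$ is the rigid dualizing complex in
the sense of \cite{VdB, YZ}.

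Let $\cA$ be a coherent DG algebra on $X$. The functor
$\mrm{D} := \sRHom_{\cO_X}(-, R)$ exchanges $\Db(\cA)$ and
$\Db(\cA^{\op})$. The morphism $\id \to \mrm{D} \mrm{D}$ is invertible,
since this can be checked over $\cO_X$. Put
$\Ae := \cA \boxtimes \cA^{\op}$. As $X$ is separated, $\Delta_* \cA$
belongs to $\Db(\Ae)$.

\begin{dfn}
The {\em polarized square} of $M \in \Db(\cA)$ and
$N \in \Db(\cA^{\op})$ is the complex
\[ \Sq_{\cA}(M, N) := \RHom_{\Ae}(\Delta_* \cA, M \boxtimes N) . \]
\end{dfn}

\begin{thm} \label{thm3.1}
Let $\cA$ be a coherent DG algebra on $X$. For $M, N \in \Db(\cA)$
there is an isomorphism
\[ \Sq_{\cA}(N, \mrm{D} M) \cong \RHom_{\cA}(M, N) \]
of bimodules over $\Db(\cA)$.
\end{thm}

The proof uses a K\"unneth formula.

\begin{lem} \label{lem3.1}
Let $\cA$ and $\cB$ be coherent DG algebras on $X$ and $Y$. For
$M, M' \in \Db(\cA)$ and $N, N' \in \Db(\cB)$ the canonical morphisms
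\[ \begin{aligned}
\sRHom_{\cA}(M, M') \boxtimes \sRHom_{\cB}(N, N') & \to
\sRHom_{\cA \boxtimes \cB}(M \boxtimes N, M' \boxtimes N') , \\
\RHom_{\cA}(M, M') \otimes \RHom_{\cB}(N, N') & \to
\RHom_{\cA \boxtimes \cB}(M \boxtimes N, M' \boxtimes N')
\end{aligned} \]
are isomorphisms.
\end{lem}

\begin{proof}
The first assertion is local, and it is clear when $M$ and $N$ are
finite extensions of shifts of $\cA$ and $\cB$. Since $M'$ and $N'$
have bounded cohomology, in any given degree we may replace $M$ and $N$
with sufficiently good local approximations. This proves the first
assertion. It also shows that the complexes involved have coherent
cohomology sheaves, vanishing in low degrees. The second assertion now
follows from the K\"unneth formula for quasi-coherent cohomology.
\end{proof}

\begin{proof}[Proof of the theorem]
By biduality and Lemma \ref{lem3.1}, the latter applied to the
structure sheaves, there is an $\Ae$-linear isomorphism
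\[ N \boxtimes \mrm{D} M \cong
\sRHom_{\cO_{X \times X}}(\mrm{D} N \boxtimes M, R \boxtimes R) . \]
Here $\mrm{D} N \boxtimes M$ is a right DG $\Ae$-module. Next,
\[ (\mrm{D} N \boxtimes M) \Lot_{\Ae} \Delta_* \cA \cong
\Delta_* (\mrm{D} N \Lot_{\cA} M) \]
in $\msf{D}(\cO_{X \times X})$. To see this, resolve $\mrm{D} N$ and
$M$ by DG modules that are semi-free on extensions by zero of
restrictions of $\cA$. The external product of these resolutions is of
the same kind over $\Ae$, and the underived formula is immediate. We
obtain
\[ \begin{aligned}
\Sq_{\cA}(N, \mrm{D} M)
& \cong \RHom_{\cO_{X \times X}}
\bigl( \Delta_* (\mrm{D} N \Lot_{\cA} M), R \boxtimes R \bigr) \\
& \cong \RHom_{\cO_X}
\bigl( \mrm{D} N \Lot_{\cA} M, \Delta^!(R \boxtimes R) \bigr) \\
& \cong^{\dag} \RHom_{\cO_X}(\mrm{D} N \Lot_{\cA} M, R) \\
& \cong \RHom_{\cA}(M, \mrm{D} \mrm{D} N) \cong \RHom_{\cA}(M, N) .
\end{aligned} \]
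The isomorphism $\dag$ is induced by the rigidifying isomorphism
(\ref{eqn3.1}), and the others are adjunctions and biduality. Each is a
morphism of quasi-functors in $M$ and $N$.
\end{proof}

\begin{cor} \label{cor3.1}
For every coherent DG algebra $\cA$ the DG category $\Db(\cA)$ is
smooth.
\end{cor}

\begin{proof}
Write $\msf{C} := \Db(\cA)$. To $W \in \Db(\Ae)$ attach the
$\msf{C}$-bimodule
\[ \Theta(W) : (M, N) \mapsto
\RHom_{\Ae}(W, N \boxtimes \mrm{D} M) . \]
The contravariant functor $\Theta$ is exact. By Lemma \ref{lem3.1} and
duality,
\[ \Theta(P \boxtimes Q)(M, N) \cong
\msf{C}(P, N) \otimes \msf{C}(M, \mrm{D} Q) , \]
so $\Theta(P \boxtimes Q)$ is representable. Proposition \ref{prop2.1}
implies that $\Theta(W)$ is perfect for every $W$. By Theorem
\ref{thm3.1}, $\Theta(\Delta_* \cA)$ is the bimodule of
$\id_{\msf{C}}$.
\end{proof}

\section{Finiteness and Nilpotent Ideals} \label{sec4}

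We next show that homotopy finiteness lifts along square zero
extensions. For such an extension $\cA \to \cB$ the functor
$\cB \Lot_{\cA} -$ usually destroys boundedness. For this reason we
first enlarge $\cA$ to an Auslander algebra.

\begin{thm} \label{thm4.1}
Let $\cA$ be a coherent DG algebra on $X$, let $\cN \subset \cA$ be an
ideal with $\cN^2 = 0$, and let $\cB := \cA / \cN$. If $\Db(\cB)$ is
homotopically finite, then so is $\Db(\cA)$.
\end{thm}

\begin{proof}
Since $\cN^2 = 0$, the second matrix below is an ideal in the first.
Define the coherent DG algebra
\[ \Lambda :=
\begin{bmatrix} \cA & \cA \\ \cN & \cA \end{bmatrix} \Big/
\begin{bmatrix} 0 & \cN \\ 0 & \cN \end{bmatrix} =
\begin{bmatrix} \cA & \cB \\ \cN & \cB \end{bmatrix} . \]
Let $e_1$ and $e_2$ be its diagonal idempotents.

\medskip \noindent Step 1.
We prove that $\Db(\Lambda)$ is homotopically finite. We have
$e_2 \Lambda e_2 = \cB$. The column $\Lambda e_2$ is a free right DG
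$\cB$-module, whose basis consists of the two matrix units in that
column. Hence multiplication identifies
$\Lambda e_2 \otimes_{\cB} e_2 \Lambda$ with the ideal
$\left[ \begin{smallmatrix} \cN & \cB \\ \cN & \cB
\end{smallmatrix} \right]$.
The quotient by this ideal is $\cA / \cN = \cB$. We get an exact
sequence of DG $\Lambda$-bimodules
\[ 0 \to \Lambda e_2 \otimes_{\cB} e_2 \Lambda \to \Lambda \to \cB
\to 0 . \]
As a right DG module its first term is a sum of two copies of
$e_2 \Lambda$, so it is K-flat. Therefore there is a distinguished
triangle of functors of $M \in \Db(\Lambda)$:
\[ \Lambda e_2 \otimes_{\cB} e_2 M \to M \to \cB \Lot_{\Lambda} M
\to . \]
The first functor factors through $\Db(\cB)$, by way of
$M \mapsto e_2 M$. The triangle shows that the DG $\cB$-module
$\cB \Lot_{\Lambda} M$ has bounded coherent cohomology. So the third
functor also factors through $\Db(\cB)$. Both are thus finitely
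dominated. By Corollary \ref{cor3.1} the category $\Db(\Lambda)$ is
smooth, and Theorem \ref{thm1.1} applies.

\medskip \noindent Step 2.
We have $e_1 \Lambda e_1 = \cA$. The product of the lower left entry of
$\Lambda$ with the upper right entry is zero, so
$\Lambda / \Lambda e_1 \Lambda \cong \cB$. By Lemma \ref{lem2.2},
$\Db(\cA)$ is the quotient of $\Db(\Lambda)$ by the thick subcategory
generated by an image of $\Db(\cB)$. The category $\Db(\cB)$ has a
single generator, because it is homotopically finite. Lemma
\ref{lem1.1} completes the proof.
\end{proof}

\section{The Diagonal of a Proper Scheme} \label{sec5}

We now come to the step that replaces resolution of singularities.

\begin{thm} \label{thm5.1}
Let $X$ be proper, and let $\cA$ be a coherent algebra on $X$. Let
$U \subset X$ be an affine open set such that $\cA(U)$ has finite
global dimension. Let $Z$ be the reduced complement of $U$, with ideal
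$\cI$, and write $\msf{C} := \Db(\cA)$. Then for some $n \geq 1$ the
functor $\id_{\msf{C}}$ lies in the thick subcategory of
$\Fun(\msf{C}, \msf{C})$ generated by the functors that factor through
$\Perf \K$ or through $\Db(\cA / \cI^n \cA)$.
\end{thm}

We first prove the corresponding statement for the bimodule
$\Delta_* \cA$, using two results of Thomason
\cite[Lemma 3.4 and Theorem 3.6]{Th}.
\begin{enumerate}
\item[(T1)] Every closed subset of a noetherian scheme is the support
of a perfect complex.
\item[(T2)] If a morphism of perfect complexes on a noetherian scheme
vanishes after derived restriction to every residue field, then one of
its tensor powers is zero.
\end{enumerate}

Perfect complexes $E$ on $X$ act on $\Db(\Ae)$ by
\[ E \star W := \mrm{p}_2^* E \Lot_{\cO_{X \times X}} W . \]
Note that
\[ E \star (M \boxtimes N) \cong M \boxtimes (E \Lot_{\cO_X} N) , \qquad
E \star \Delta_* \cA \cong \Delta_* (E \Lot_{\cO_X} \cA) . \]
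Let $\msf{E} \subset \Db(\Ae)$ be the thick subcategory generated by
the objects $E \star (M \boxtimes \cA)$, where $M \in \Db(\cA)$ and $E$
is perfect. It is stable under the action, so the action descends to
the Verdier quotient $\Db(\Ae) / \msf{E}$.

\begin{lem} \label{lem5.1}
In the situation of the theorem there is a perfect complex $K$ on $X$,
supported on $Z$, such that $\Delta_* \cA$ lies in the thick
subcategory generated by $\msf{E}$ and $K \star \Delta_* \cA$.
\end{lem}

\begin{proof}
Step 1. By (T1) choose a perfect complex $G$ whose support is $Z$.
Complete the coevaluation morphism to a distinguished triangle
\[ J \xrightarrow{\xi} \cO_X \to G^{\vee} \Lot_{\cO_X} G \to . \]
Write $\xi^a : J^a \to \cO_X$ for the $a$-th derived tensor power of
$\xi$. The restriction of $\xi$ to $U$ is an isomorphism. At a point of
$Z$ the derived fiber of $G$ is nonzero, so the fiber of the
coevaluation is split injective and the fiber of $\xi$ is zero. Let
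$i : Z \to X$ be the inclusion. By (T2) there is $m$ such that
$\mrm{L} i^* \xi^m = 0$.

\medskip \noindent Step 2.
Let $\msf{T}$ consist of the objects $W \in \Db(\Ae)$ such that, for
some $a$, the morphism $\xi^a \star W : J^a \star W \to W$ vanishes in
$\Db(\Ae) / \msf{E}$. We claim that $\msf{T}$ is thick. It is plainly
closed under shifts and direct summands. Consider a triangle
$W' \xrightarrow{u} W \xrightarrow{v} W''$ such that
$\xi^a \star W' = 0$ and $\xi^b \star W'' = 0$ in the quotient. By
naturality $v \circ (\xi^b \star W) = 0$ there. Hence
$\xi^b \star W = u \circ h$ for some $h : J^b \star W \to W'$. Using
naturality again,
\[ \xi^{a+b} \star W =
u \circ h \circ \bigl( \xi^a \star (J^b \star W) \bigr) =
u \circ (\xi^a \star W') \circ (J^a \star h) = 0 . \]
So $W \in \msf{T}$.

\medskip \noindent Step 3.
We show that $\msf{T} = \Db(\Ae)$. Fix $M \in \Db(\cA)$. The object
$M \boxtimes \cA$ is in $\msf{E}$, and hence in $\msf{T}$. Let $N$ be a
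coherent right $\cA / \cI \cA$-module. There is an isomorphism
\[ E \Lot_{\cO_X} N \cong i_* (\mrm{L} i^* E \Lot_{\cO_Z} N) \]
in $\msf{D}(\cA^{\op})$, natural in $E$. By Step 1 it follows that
$\xi^m \star (M \boxtimes N) = 0$, so $M \boxtimes N \in \msf{T}$.

Since $\cA(U)$ has finite global dimension, Lemma \ref{lem2.1}(2) and
(\ref{eqn1.1}) show that $\Db(\cA^{\op})$ is generated by $\cA$
together with these modules $N$. Thus $\msf{T}$ contains all external
products, and Proposition \ref{prop2.1} gives the assertion.

\medskip \noindent Step 4.
By Step 3 we can choose $a$ such that $\xi^a \star \Delta_* \cA$
vanishes in the quotient. Let $K$ be the cone of $\xi^a$. It is perfect
and supported on $Z$. In the quotient, $\Delta_* \cA$ is a direct
summand of $K \star \Delta_* \cA$. Now use (\ref{eqn1.1}).
\end{proof}

\begin{proof}[Proof of the theorem]
For a coherent algebra $\cB$ on $X$ and an object
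$W \in \Db(\cB \boxtimes \cA^{\op})$, define
\[ \Phi_W : \msf{C} \to \msf{D}(\cB) , \quad
\Phi_W(N) := \mrm{R} \mrm{p}_{1*}
\bigl( W \Lot_{\mrm{p}_2^{-1} \cA} \mrm{p}_2^{-1} N \bigr) . \]
This construction is exact in $W$, and it commutes with restriction of
scalars in $\cB$. Taking $\cB = \cA$, we get an exact functor
\[ \Phi : \Db(\Ae) \to \Fun(\msf{C}, \msf{D}(\cA)) . \]
Its target contains $\Fun(\msf{C}, \msf{C})$ as a thick subcategory.
Let us compute $\Phi$ on the objects that occur in Lemma \ref{lem5.1}.

First, $\Phi_{\Delta_* \cA} \cong \id_{\msf{C}}$.

Second, for $W = E \star (M \boxtimes \cA)$ the K\"unneth formula gives
\[ \Phi_W(N) \cong M \otimes \mrm{R} \Gamma(X, E \Lot_{\cO_X} N) . \]
Because $X$ is proper and $E$ is perfect, the second factor is in
$\Perf \K$. So $\Phi_W$ is an endofunctor of $\msf{C}$ that factors
through $\Perf \K$.

Third, let $W = K \star \Delta_* \cA$. Then
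$\Phi_W \cong K \Lot_{\cO_X} -$, which is an endofunctor of $\msf{C}$.
The cohomology of $W$ is supported on $Z \times X$. By Lemma
\ref{lem2.1}(3) there is $n$ such that $W$ is obtained by restriction
of scalars from some
\[ W' \in \Db \bigl( (\cA / \cI^n \cA) \boxtimes \cA^{\op} \bigr) . \]
So $\Phi_W$ is $\Phi_{W'}$ followed by restriction of scalars. The
cohomology sheaves of $\Phi_{W'}(N)$ are those of $K \Lot_{\cO_X} N$,
and therefore $\Phi_{W'}$ takes values in $\Db(\cA / \cI^n \cA)$.

The theorem follows by applying $\Phi$ to Lemma \ref{lem5.1}.
\end{proof}

The next example is not needed in what follows. It is the case that
suggested the method, and in it the decomposition can be restated using the
relative squaring operation of \cite{YZ}.

\begin{exa} \label{exa5.1}
Let $B$ be a domain that is finite over a polynomial subalgebra
$A = \K[t_1, \ldots, t_d]$, with separable extension of fraction
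fields. Unless $B$ is Cohen--Macaulay it is not flat over $A$, so we
fix a K-flat DG algebra resolution $\tilde{B} \to B$ over $A$. Then
\[ \Sq_{B/A} B = \RHom_{\tilde{B} \otimes_A \tilde{B}}
(B, \tilde{B} \otimes_A \tilde{B}) . \]
Composition with the multiplication map gives a homomorphism
$\mrm{H}^0 \Sq_{B/A} B \to B$. Its image is the derived Noether
different of \cite{IT}. The cohomology of
$\tilde{B} \otimes_A \tilde{B}$ is bounded and finitely generated over
$A$, so this square commutes with localization in $A$. At the generic
point the separability idempotent maps to $1$. Hence the image contains
some $f \neq 0$.

It follows that multiplication by $f$ on the identity functor factors
through $T := B \Lot_A -$. So modulo $\thick(T)$ the identity is a
direct summand of the cone of $f$, which is the functor
$B/(f) \Lot_B -$. The functor $T$ factors through $\Perf A$, and the
cone factors through the bounded derived category of finitely generated
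$B/(f)$-modules.
\end{exa}

\section{Homotopy Finiteness} \label{sec6}

It remains to assemble the pieces. To pass from proper schemes to
arbitrary ones we need to extend algebras across a boundary.

\begin{lem} \label{lem6.1}
Let $j : X \to \bar{X}$ be an open immersion. Every coherent algebra
$\cA$ on $X$ is the restriction of a coherent algebra on $\bar{X}$.
\end{lem}

\begin{proof}
Choose a coherent $\cO_{\bar{X}}$-submodule $M \subset j_* \cA$ with
$M|_X = \cA$. Let $\bar{\cA} \subset j_* \cA$ be the sheaf of local
sections $a$ such that $a M \subset M$. It is a quasi-coherent
$\cO_{\bar{X}}$-subalgebra, and $\bar{\cA}|_X = \cA$. A section that
acts as zero on $M$ kills the section $1$ over $X$, so it is zero. Thus
$\bar{\cA}$ embeds in $\mcal{E}nd_{\cO_{\bar{X}}}(M)$, and it is
coherent.
\end{proof}

\begin{thm} \label{thm6.1}
Let $\K$ be a perfect field, let $X$ be a separated $\K$-scheme of
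finite type, and let $\cA$ be a coherent DG algebra on $X$. Then
$\Db(\cA)$ is homotopically finite over $\K$.
\end{thm}

\begin{proof}
Step 1. Suppose that $X$ is proper and $\cA = \cA^0$. We may assume
$\cA \neq 0$. By noetherian induction we may also assume that
$\Db(\cA / \mcal{J})$ is homotopically finite for every nonzero ideal
$\mcal{J}$.

If $\cA$ has a nonzero ideal of square zero, then Theorem \ref{thm4.1}
applies. Otherwise take $U$ as in Lemma \ref{lem2.3}(ii), and let $\cI$
be the ideal of its complement. Since $\cA|_U \neq 0$, all the ideals
$\cI^n \cA$ are nonzero. So the categories $\Db(\cA / \cI^n \cA)$ are
homotopically finite. By Theorem \ref{thm5.1} the identity functor of
$\Db(\cA)$ lies in the thick subcategory generated by finitely
dominated functors. By Corollary \ref{cor3.1} the category $\Db(\cA)$
is smooth. Theorem \ref{thm1.1} shows that it is homotopically finite.

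\medskip \noindent Step 2.
Now let $X$ be arbitrary, still with $\cA = \cA^0$. By Nagata's theorem
\cite{Co}, $X$ is an open subscheme of a proper scheme $\bar{X}$.
Extend $\cA$ to $\bar{\cA}$ using Lemma \ref{lem6.1}, and let $\cI$ be
the ideal of $\bar{X} - X$. By Step 1 both $\Db(\bar{\cA})$ and
$\Db(\bar{\cA} / \cI \bar{\cA})$ are homotopically finite. In
particular the second one has a single generator. According to Lemma
\ref{lem2.1}(2), $\Db(\cA)$ is the quotient of $\Db(\bar{\cA})$ by the
thick subcategory generated by this object. Apply Lemma \ref{lem1.1}.

\medskip \noindent Step 3.
In general $\cA$ is concentrated in degrees $-n, \ldots, 0$, and we use
induction on $n$. The case $n = 0$ is Step 2. For $n > 0$ let
$\cN \subset \cA^{-n}$ be the kernel of the differential. This is an
ideal, and $\cN^2 = 0$ for degree reasons. The homomorphism
$\cA / \cN \to \tau^{\geq -n+1} \cA$ is a quasi-isomorphism of coherent
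DG algebras. By the induction hypothesis $\Db(\cA / \cN)$ is
homotopically finite, and Theorem \ref{thm4.1} finishes the proof.
\end{proof}

\begin{cor} \label{cor6.1}
Over a perfect field $\K$ the following DG categories are homotopically
finite.
\begin{enumerate}
\item $\Db(\cO_X)$ and the singularity category $\Db(\cO_X) / \Perf X$,
for any separated finite type scheme $X$. In particular $\Perf X$, when
$X$ is smooth.
\item The bounded derived category of finitely generated $B$-modules,
where $B$ is a $\K$-algebra that is finite over a finitely generated
central subalgebra.
\item The bounded derived category of $G$-equivariant coherent sheaves
on a quasi-projective scheme $Y$, where $G$ is a finite group of any
order acting on $Y$ over $\K$.
\item The bounded coherent derived category of the derived zero locus
of a section of a vector bundle on a separated finite type scheme.
\end{enumerate}
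\end{cor}

\begin{proof}
For (1) take $\cA = \cO_X$. The category $\Perf X$ has a single
generator \cite{BV}, so Lemma \ref{lem1.1} applies to the quotient. For
(2) take $X$ to be the spectrum of the central subalgebra. For (3) let
$f : Y \to X := Y/G$ be the quotient morphism, which is finite, and let
$\cA$ be the skew group algebra of $G$ over $f_* \cO_Y$. For (4) let
$\cA$ be the Koszul complex of the section.
\end{proof}

\begin{rem} \label{rem6.1}
The hypothesis on $\K$ cannot be weakened. Suppose that $\K$ has
characteristic $p$ and that $a \in \K$ is not a $p$-th power. Let
$L := \K(a^{1/p})$. Then $L \otimes L \cong L[t] / (t^p)$, and $L$ has
infinite projective dimension over this ring. So for
$X = \opn{Spec} L$ the category $\Db(\cO_X)$ is not smooth, and hence
not homotopically finite.
\end{rem}

\begin{rem}
In characteristic $0$, Efimov \cite{Ef1} proves more: $\Db(\cO_X)$ is
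the quotient of a smooth and proper DG category by a thick subcategory
with one generator. We do not obtain this in positive characteristic.
By \cite{Ef2} it is not a formal consequence of homotopy finiteness.
\end{rem}

\end{document}
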